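\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\gr}{\operatorname{\mathsf{gr}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}
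\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title{Conformal blocks of quasi-lisse vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conformal blocks of a quasi-lisse vertex operator algebra
are finite-dimensional on every smooth or nodal projective curve, with
coefficients in arbitrary finitely generated ordinary modules and, more
generally, in holonomic modules. In particular, the fusion rules between
simple ordinary modules are finite. This extends the known theorem for
$C_2$-cofinite algebras, and the genus one theory of Arakawa and Kawasetsu.
Following the approach of Etingof and Schedler to Poisson traces, we bound the
coinvariants by the pushforward to a point of a holonomic $D$-module. To prove
holonomicity, we show that a Poisson cone with finitely many symplectic leaves
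and a bracket of negative degree has symplectic singularities after
normalization.
\end{abstract}
\maketitle

\section{Introduction}

This paper answers the question of whether a quasi-lisse vertex operator
algebra has finite-dimensional spaces of conformal blocks in every genus. We
show that it does, with no assumption of rationality, simplicity, or
$C_1$-cofiniteness of the modules. The argument adapts the method by which
Etingof and Schedler computed the traces on finite $\cW$-algebras
\cite{ESw,ESdm}: a space of quantum coinvariants is bounded by the pushforward
of a $D$-module that encodes Hamiltonian flow, and this $D$-module is
controlled by a resolution of singularities. In their setting the resolution
is the Springer resolution. In ours no symplectic resolution is available, and
we prove instead that the symplectic form on each leaf of the associated
variety extends to any resolution of the closure of the leaf.

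\subsection{Definition of quasi-lisse vertex algebras}

Throughout, $V=\bigoplus_{p\ge0}V_p$ is a vertex operator algebra over $\CC$,
graded by integer conformal weights, with $V_0=\CC$. We write
$Y(u,t)=\sum_k u_{(k)}t^{-k-1}$. The quotient
\[
R:=V/V_{(-2)}V,\qquad uv:=u_{(-1)}v,\qquad \{u,v\}:=u_{(0)}v,
\]
is a graded Poisson algebra whose bracket has degree $-1$ \cite{Zhu}. The
\emph{associated variety} $X_V$ is $\Spec R$ with its reduced structure. One
calls $V$ \emph{quasi-lisse} \cite{AK} if $R$ is finitely generated and $X_V$
has finitely many symplectic leaves. If moreover $X_V$ is a point, $V$ is
called lisse, or $C_2$-cofinite.

Examples include the simple affine vertex algebras at admissible level and
their Drinfeld--Sokolov reductions at even nilpotent elements \cite{Ara}. The
vertex algebras attached to four-dimensional superconformal field theories are
conjectured to be quasi-lisse \cite{BR}.

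\subsection{Holonomic modules}\label{ss:mod}

By a module we mean a weak $V$-module admitting a grading
$M=\bigoplus_{m\ge0}M(m)$ with $u_{(k)}M(m)\subset M(m+p-k-1)$ for
$u\in V_p$. We call it \emph{ordinary} if the $M(m)$ can be taken
finite-dimensional. We do not require $L_0$ to be semisimple.

Suppose that $M$ is generated by a finite-dimensional subspace $M^\circ$. As in
\cite{Li}, let $F_pM$ be the span of the vectors
$u^1_{(k_1)}\cdots u^r_{(k_r)}m$, where $m\in M^\circ$ and the weights of the
$u^i$ have sum at most $p$. For $u\in V_p$, the mode $u_{(k)}$ induces an
operator $\bar u_{(k)}$ of degree $p$ on $\gr M$. By the commutator formula,
these operators generate a commutative algebra $A_M\subset\End(\gr M)$. Since
$M^\circ$ generates $\gr M$ over $A_M$, an element of $A_M$ which kills
$M^\circ$ is zero. Thus $\bar u_{(k)}=0$ for $k\gg0$. The formulas for the
modes of $L_{-1}u$ and of a normally ordered product now show that
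\begin{equation}\label{e:phi}
\phi_M:R\to A_M((t)),\qquad \phi_M(u):=\sum_k\bar u_{(k)}t^{-k-1},
\end{equation}
is a well-defined algebra homomorphism.

For $u\in V_p$ and $k\ge p$, the mode $u_{(k)}$ is locally nilpotent, so
$\bar u_{(k)}$ is nilpotent. Hence we obtain a homomorphism
\begin{equation}\label{e:chi}
\chi_M:R\to (A_M)_{\mathrm{red}}[[t]],\qquad
\chi_M(u):=t^p\phi_M(u)\quad(u\in R_p).
\end{equation}
Let $Z_M\subset X_V$ be the zero set of the kernel of $\chi_M|_{t=0}$.
Borrowing the terminology of \cite{Los}, we call $M$ \emph{holonomic} if, for
some choice of $M^\circ$, the variety $Z_M$ meets each symplectic leaf in an
isotropic subvariety.

Every finitely generated ordinary module is holonomic. Indeed, the zero modes
$u_{(p-1)}$ act locally finitely on it, so $\bar u_{(p-1)}$ is nilpotent for
$p>0$, and $Z_M$ is at most a point. Highest weight modules over a quasi-lisse
affine vertex algebra are also holonomic. In that case $Z_M$ lies in the
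nilradical of a Borel subalgebra, whose intersection with each nilpotent orbit
is isotropic \cite[\S3.3]{CG}.

\subsection{Conformal blocks}\label{ss:blocks}

Let $C$ be a connected projective curve with at worst nodes, and let $\Omega$
be its dualizing sheaf. Fix distinct smooth points $c_1,\dots,c_n$ such that
$U:=C\setminus\{c_1,\dots,c_n\}$ is affine, and a formal coordinate $t_i$ at
each $c_i$. Set $\cK:=\prod_i\CC((t_i))$, and let $\Res$ denote the sum of the
coefficients of the $t_i^{-1}$.

Given modules $M_1,\dots,M_n$, an element $u\otimes f\in V\otimes\cK$ acts on
$M:=M_1\otimes\dots\otimes M_n$ by $\sum_i\Res_{t_i}f_i(t_i)Y(u,t_i)$, with the
$i$-th term acting on $M_i$. The algebra $V$ determines a filtered sheaf $\cV$
on $C$ with $\gr_p\cV\cong V_p\otimes\Omega^{-p}$; see \cite[Chapter 6]{FBZ}
for smooth curves and \cite[\S2]{DGT} for nodal ones. Expansion at the $c_i$
maps $\Gamma(U,\cV\otimes\Omega)$ to $V\otimes\cK$. The space of
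\emph{coinvariants} is
\[
\VV(C;M_1,\dots,M_n):=M/\Gamma(U,\cV\otimes\Omega)M,
\]
and its dual is the space of \emph{conformal blocks}.

We will use only one property of this construction. Since $U$ is affine, for
each $u\in V_p$ and $\mu\in\Gamma(U,\Omega^{1-p})$ there is a section of
$\cV\otimes\Omega$ on $U$ whose expansion satisfies
\begin{equation}\label{e:sigma}
\sigma_{u,\mu}\in u\otimes\mu+V_{\le p-1}\otimes\cK .
\end{equation}
Here $\mu$ is viewed in $\cK$ by means of the trivializations $(dt_i)^{1-p}$.

\subsection{The main results}

\begin{theorem}\label{t:main}
Let $V$ be quasi-lisse, and let $M_1,\dots,M_n$ be holonomic modules, for
example finitely generated ordinary modules. Then $\VV(C;M_1,\dots,M_n)$ is
finite-dimensional for every pointed curve $C$ as above.
\end{theorem}

\begin{corollary}\label{c:fusion}
If $V$ is quasi-lisse and $M_1,M_2,M_3$ are simple ordinary modules, then the
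space of intertwining operators of type $\binom{M_3}{M_1\,M_2}$ is
finite-dimensional.
\end{corollary}

\begin{proof}
The contragredient module $M_3'$ is again simple and ordinary. An intertwining
operator $\mathcal Y$ is determined by the functional
$\langle m_3',\mathcal Y(m_1,1)m_2\rangle$, which is a conformal block on
$\mathbb P^1$ with marked points $\infty,1,0$.
\end{proof}

\begin{remark}
For lisse $V$, finite-dimensionality goes back to Zhu \cite{Zhu} in genus one.
It was proved by Abe and Nagatomo \cite{AN} on smooth curves, and by Damiolini,
Gibney and Tarasca \cite{DGT} on stable curves. In genus zero it is known for
$C_1$-cofinite modules over any $V$ \cite{Hua}.

For quasi-lisse $V$, Arakawa and Kawasetsu \cite{AK} observed that $R/\{R,R\}$
is finite-dimensional by \cite{ESdm}, and derived modular differential
equations for characters. This also bounds the vacuum conformal blocks in genus
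one; see \cite{EH}. For affine vertex algebras on smooth curves, one can
approach the problem through localization on the moduli stack of bundles
\cite{BD} and the theorem that the global nilpotent cone is Lagrangian
\cite{Lau,Gin}. To our knowledge, for general quasi-lisse $V$ the question was
open in every genus greater than one, even for the vacuum module.
\end{remark}

\begin{remark}
Theorem \ref{t:main} concerns one curve at a time. We do not claim that the
dimension is constant in families, and we do not treat higher chiral homology.
\end{remark}

\subsection{Symplectic singularities}

The geometric input for Theorem \ref{t:main} is the following result, which
makes no reference to vertex algebras.

\begin{theorem}\label{t:symp}
Let $R=\bigoplus_{p\ge0}R_p$ be a finitely generated graded Poisson algebra
with $R_0=\CC$ and bracket of degree $-l<0$. Suppose that
$X=(\Spec R)_{\mathrm{red}}$ has finitely many symplectic leaves. Then, for
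every leaf $S$, the symplectic form $\omega_S$ extends to a regular form on any
resolution of $\overline S$. Equivalently, the normalization of $\overline S$
has symplectic singularities in the sense of Beauville \cite{Bea}.
\end{theorem}

In particular, the normalization of each irreducible component of $X_V$ has
symplectic singularities when $V$ is quasi-lisse.

\begin{remark}
Kaledin \cite{Kal} proved that a variety with symplectic singularities has
finitely many leaves. Theorem \ref{t:symp} is a converse for cones. Its proof
combines a weight estimate, in the spirit of Flenner's criterion for rational
quasihomogeneous singularities \cite{Fle}, with a use of duality and
Grauert--Riemenschneider vanishing like that in \cite{Kov}.
\end{remark}

\section{A variant of the construction of \cite{ESdm,ESw}}

To an affine Poisson variety $X$, Etingof and Schedler attach the $D$-module
whose relations are the equations of $X$ and the Hamiltonian vector fields. Its
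underived pushforward to a point is $\cO(X)/\{\cO(X),\cO(X)\}$, and this
surjects onto the associated graded space of the zeroth Hochschild homology of
any filtered quantization. When $X$ has finitely many leaves, the $D$-module is
holonomic, so both spaces are finite-dimensional.

For conformal blocks we will not write down the relations. We obtain the
$D$-module as the limit at $\hbar=0$ of a module over the following algebra.
Let $x=(x_1,\dots,x_N)$ and $\xi=(\xi_1,\dots,\xi_N)$. Let $\cW$ be the algebra
of series $\sum_{k,\alpha}\hbar^k\xi^\alpha c_{k\alpha}(x)$, with
$c_{k\alpha}\in\CC[x]$, in which $\hbar$ is central and
\[
[x_i,x_j]=[\xi_i,\xi_j]=0,\qquad [x_i,\xi_j]=\hbar\delta_{ij}.
\]
It is $\hbar$-adically complete and $\cW/\hbar\cW=\CC[x][[\xi]]$, so it is
noetherian. The next statement is a formal analogue of the finiteness theorem
for holonomic deformation quantization modules \cite{KS}, which was applied to
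skein modules in \cite{GJS}.

\begin{proposition}\label{p:finite}
Let $\cH$ be a finitely generated $\cW$-module such that every prime of
$\CC[x][[\xi]]$ in the support of $\cH/\hbar\cH$ has height at least $N$. Let
$E$ be a vector space. Suppose that there is a $\CC[\hbar]$-linear map
$q:\cH\to E[[\hbar]]$ which kills each $\xi_j\cH$ and is surjective modulo
$\hbar$. Then $E$ is finite-dimensional.
\end{proposition}

\begin{proof}
We may divide $\cH$ by its $\hbar$-torsion. Put $y_j:=\xi_j/\hbar$, and set
\[
\cB:=\sum_\alpha y^\alpha\cW\subset\cW[\hbar^{-1}],\qquad
\cP:=\sum_\alpha y^\alpha\cH\subset\cH[\hbar^{-1}],\qquad P:=\cP/\hbar\cP.
\]
Since $[y_j,\cW]\subset\cW$, the algebra $\cB$ is a quotient of an iterated Ore
extension of $\cW$, and is noetherian. The $\cB$-module $\cP$ is finitely
generated. Let $D$ be the Weyl algebra generated by the $x_j$ and the
$y_j=-\partial/\partial x_j$. Then $\cB\subset D[[\hbar]]$ and
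$\cB=D+\hbar\cB$, so $\cB/\hbar\cB=D$. Thus $P$ is a finitely generated
$D$-module on $\CC^N$.

The extension of $q$ to $\cH[\hbar^{-1}]$ kills each $y_j\cP$, and therefore
maps $\cP$ into $E[[\hbar]]$. Hence $E$ is a quotient of $P/\sum_jy_jP$, the
underived pushforward of $P$ to a point. It suffices to show that $P$ is
holonomic.

Let $(\cR,\cQ)$ be either $(\cW,\cH)$ or $(\cB,\cP)$. The right modules
$T^i:=\Ext^i_\cR(\cQ,\cR)$ are finitely generated, and there are exact
sequences
\begin{equation}\label{e:ext}
0\to T^i/\hbar T^i\to\Ext^i_{\cR/\hbar\cR}(\cQ/\hbar\cQ,\cR/\hbar\cR)
\to\ker(\hbar|_{T^{i+1}})\to0.
\end{equation}
For $(\cW,\cH)$, the middle term vanishes when $i<N$, because $\CC[x][[\xi]]$
is regular. So $T^i=0$ for $i<N$ by Nakayama's lemma. The two pairs coincide
after inverting $\hbar$. Hence for the pair $(\cB,\cP)$, which we consider from
now on, $T^i$ is $\hbar$-torsion when $i<N$.

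Suppose that $P\ne0$, and let $j$ be the codimension of its characteristic
variety. Recall that $\Ext^i_D(P,D)$ vanishes for $i<j$, that its
characteristic variety has codimension exactly $j$ for $i=j$, and that this
codimension is at least $i$ for all $i$ \cite[\S D.4]{HTT}. Assume that $j<N$.
By \eqref{e:ext} for $i=j-1$, the torsion module $T^j$ has no $\hbar$-torsion,
so it is zero. Therefore $\Ext^j_D(P,D)$ embeds in the $\hbar$-torsion
submodule $T$ of $T^{j+1}$. On the other hand,
\[
T/\hbar T\subset T^{j+1}/\hbar T^{j+1}\subset\Ext^{j+1}_D(P,D),
\]
and $T$ has a finite filtration whose layers $\hbar^kT/\hbar^{k+1}T$ are
quotients of $T/\hbar T$. So the characteristic variety of $\Ext^j_D(P,D)$ has
codimension at least $j+1$, a contradiction. Thus $j\ge N$, and $P$ is
holonomic.
\end{proof}

\section{Proof of Theorem \ref{t:symp}}

Since there are finitely many leaves, they are smooth locally closed
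subvarieties, and their closures are exactly the irreducible closed Poisson
subvarieties of $X$ \cite[\S3]{BG}. Each leaf $S$ is stable under $\CC^*$, and
$\omega_S$ has weight $l$.

Given $S$, let $Y$ be the normalization of $\overline S$, and let
$\widetilde Y\to Y$ be its functorial resolution. This map is projective and
$\CC^*$-equivariant. Hamiltonian vector fields on $\overline S$ lift to $Y$
\cite{Sei}, and then to $\widetilde Y$ \cite[Corollary 4.7]{GKK}. Note that, if
$\omega_S$ is regular on $\widetilde Y$, then its pullback is regular on every
smooth variety with a dominant morphism to $\overline S$. Indeed, such a
morphism lifts to $\widetilde Y$ outside a subset of codimension two.

\subsection{Extension of the symplectic form}

\begin{lemma}\label{l:weights}
All weights of $\CC^*$ on $H^i(\widetilde Y,\cO)$ are nonnegative.
\end{lemma}

\begin{proof}
The action extends to a morphism $\mathbb A^1\times Y\to Y$. So there is a
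smooth variety $Y'$, proper and birational over
$\mathbb A^1\times\widetilde Y$, on which the action map to $\widetilde Y$ is a
morphism. Pullback gives a map
\[
H^i(\widetilde Y,\cO)\to H^i(Y',\cO)=\CC[z]\otimes H^i(\widetilde Y,\cO),
\]
where $z$ is the coordinate on $\mathbb A^1$. After inverting $z$, this is the
coaction. Hence no negative power of $z$ occurs in the coaction.
\end{proof}

We prove the theorem by induction on $\dim S=2m$. The complement of $S$ in $Y$
has codimension at least two, so $\cO(S)=\cO(Y)$. Thus
\[
G:=\Gamma(\widetilde Y,\Omega^{2m}_{\widetilde Y})=J\cdot\omega_S^m
\]
for a graded ideal $J\subset\cO(Y)$. It is enough to show that $J=\cO(Y)$. For
then $Y$ has trivial canonical class and canonical singularities, and on such a
variety every differential form on the smooth locus extends to a resolution
\cite[Theorem 1.4]{GKKP}.

Suppose that $J\neq\cO(Y)$. Let $W$ be an irreducible component of its zero
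set, of the largest dimension $w$. Hamiltonian vector fields preserve $G$ and
$\omega_S^m$. So they preserve $J$, and are tangent to $W$. Hence $W$ is finite
over the closure of a leaf $S'\ne S$, and $w=\dim S'=2m'$ with $m'<m$. Let
$\eta$ be the pullback of $\omega_{S'}^{m'}$ to $W$. It is a nonzero rational
$w$-form of weight $m'l$.

Let $\omega_Y^\bullet$ be the dualizing complex, with its natural equivariant
structure. For a finitely generated $\cO(Y)$-module $L$, put
$K_j(L):=\Ext^{-j}(L,\omega_Y^\bullet)$. This vanishes when $j$ exceeds the
dimension of the support of $L$. The module $K_w(\cO(W))$ is the canonical
module of $W$, a submodule of the rational $w$-forms on $W$. By maximality of
$w$, it injects into $K_w(\cO(Y)/J)$. We will use the graded exact sequence
\begin{equation}\label{e:K}
K_{w+1}(J)\to K_w(\cO(Y)/J)\to K_w(\cO(Y)).
\end{equation}

Choose a closed subvariety of $\widetilde Y$ which is generically finite over
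$W$, of degree $e\geq1$, and let $W'$ be a resolution of it. By induction,
$\eta$ pulls back to a regular form on $W'$. The trace of this form is $e\eta$.
So $\eta\in K_w(\cO(W))$. Since traces are compatible with composition, the
image of $e\eta$ in $K_w(\cO(Y))$ is obtained by applying the maps
\[
\Gamma(W',\Omega^w_{W'})\to
H^{2m-w}(\widetilde Y,\Omega^{2m}_{\widetilde Y})\to
H^{-w}(\omega_Y^\bullet)=K_w(\cO(Y)).
\]
The middle group is zero by the Grauert--Riemenschneider theorem. By
\eqref{e:K}, the weight $m'l$ therefore occurs in $K_{w+1}(J)$.

By the same vanishing theorem and Grothendieck duality,
$K_{w+1}(G)\cong H^{2m-w-1}(\widetilde Y,\cO)$. Its weights are nonnegative by
Lemma \ref{l:weights}. Since multiplication by $\omega_S^m$ is an isomorphism
$J\to G$ of degree $ml$, all weights of $K_{w+1}(J)$ are at least $ml$. This
contradicts $m'<m$, and proves the theorem. \qed

\subsection{Pulling back the symplectic forms}

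We now put the theorem in the form in which it will be used. Assume that $l=1$,
and normalize the forms by $\omega_S(\{f,-\},v)=v(f)$.

Let $B$ be an integral domain over $\CC$ with two derivations
$\partial_1,\partial_2$, and let $\chi:R\to B$ be a homomorphism. The generic
point of $\Spec B$ maps into a unique leaf $S$, and the derivations
$v_a:=\partial_a\circ\chi$ are tangent vectors to $S$ at this point. Define
\[
\omega(\chi):=\omega_S(v_1,v_2)\in\Frac B.
\]
This is unchanged if $B$ is embedded in a larger domain compatibly with the
derivations. If $0\ne b\in B$ is killed by $\partial_1$ and $\partial_2$, and
$\chi_b(u):=b^p\chi(u)$ for $u\in R_p$, then
\begin{equation}\label{e:scale}
\omega(\chi_b)=b\,\omega(\chi).
\end{equation}
Below, $s=(s_1,\dots,s_d)$. On rings of power series in $s$, we always take
$\partial_1,\partial_2$ to be two of the partial derivatives
$\partial/\partial s_i$.

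\begin{lemma}\label{l:pull}
(i) If $B$ is normal and noetherian, then $\omega(\chi)\in B$.

(ii) If $B=\CC[[t,s]]$, then $\omega(\chi)|_{t=0}=\omega(\chi|_{t=0})$.

(iii) Let $B=k[[s]]$, where $k=\CC((t))$. Let $h\in R\otimes k$, and let
$\xi\in\CC[[s]]$ have zero constant term. Extend $\chi$ linearly and
continuously to $\widehat R:=(R\otimes k)[[s]]$, and put
$\gamma:=\exp(-\xi\{h,-\})$. Then
\[
\omega(\chi\gamma)=\omega(\chi)-\partial_1\xi\cdot\partial_2\chi(h)
+\partial_2\xi\cdot\partial_1\chi(h).
\]
\end{lemma}

\begin{proof}
Write $\rho:\widetilde Y\to\overline S$ for the resolution, and
$\widetilde\omega$ for the extension of $\omega_S$.

(i) The localization of $B$ at a prime of height one is a discrete valuation
ring, stable under $\partial_1,\partial_2$. By properness, the map from its
spectrum to $\overline S$ lifts to $\widetilde Y$. Since $\widetilde\omega$ is
regular, $\omega(\chi)$ lies in each such localization, and hence in $B$.

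(ii) We first show that, for each leaf $S'\subset\overline S$, the form
$\beta:=\widetilde\omega-\rho^*\omega_{S'}$ vanishes generically on every
irreducible subvariety of $\rho^{-1}(S')$; compare \cite[Lemma 2.9]{Kal}. Let
$Q$ be an irreducible component of $\rho^{-1}(S')$. The lifted Hamiltonian
vector fields are tangent to $Q$. They lie in the kernel of $\beta$, and their
projections span the tangent spaces of $S'$. So to see that $\beta$ vanishes
generically on $Q$, it suffices to see that $\widetilde\omega$ vanishes on the
smooth loci of the fibers of $Q\to S'$. This holds because $\widetilde\omega$
is the differential of its contraction with the Euler vector field, and regular
one-forms on a smooth projective variety are closed. It follows that $\beta$
pulls back to zero on a resolution of $Q$. Every irreducible subvariety of $Q$
is dominated by a subvariety of this resolution, which gives the claim.

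Now lift $\chi$ to $\widetilde Y$ over the localization of $B$ at $(t)$, as in
(i), and apply the claim to the image of the closed point.

(iii) The map $\gamma$ is a Poisson automorphism of $\widehat R$ which fixes $h$
and preserves the ideal of each leaf closure. So $\chi':=\chi\gamma$ and $\chi$
determine the same leaf $S$. Extend $v_a$ to $\widehat R$, continuously and
$k[[s]]$-linearly. The tangent vectors defined by $\chi'$ are
\[
v_a'=v_a\gamma-\partial_a\xi\cdot\chi'(\{h,-\}).
\]
The rule $\omega_S(\{f,-\},v)=v(f)$ remains valid for $f\in\widehat R$, since
$df$ is an $\widehat R$-linear combination of the differentials of generators
of $R$. Write $v_1=\sum_ib_i\chi(\{f_i,-\})$, with $f_i\in R$ and
$b_i\in\Frac B$. Then $v_1\gamma=\sum_ib_i\chi'(\{\gamma^{-1}f_i,-\})$. Hence,
at the point $\chi'$,
\[
\omega_S(v_1\gamma,v_2\gamma)=\sum_ib_iv_2(f_i)=\omega(\chi),\qquad
\omega_S(\{h,-\},v_a\gamma)=v_a(h)=\partial_a\chi(h).
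\]
Expanding $\omega_S(v_1',v_2')$ gives the formula.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

We deform the coinvariants by exponentiating finitely many modes. This produces
a $\cW$-module, as in the localization construction of \cite{BD}. We then show
that its support is isotropic, by an argument modeled on Ginzburg's proof for
the global nilpotent cone \cite{Gin}, and apply Proposition \ref{p:finite}.

\subsection{The classical limit}

Filter each $M_i$ as in \S\ref{ss:mod}, so that $Z_{M_i}$ is isotropic. Give
$M$ the tensor product filtration and $\VV:=\VV(C;M_1,\dots,M_n)$ the quotient
filtration. It suffices to show that $\gr\VV$ is finite-dimensional. The space
$\gr M$ is a finitely generated module over $A:=\bigotimes_iA_{M_i}$. The maps
\eqref{e:phi} combine to a homomorphism of $\cK$-algebras
\[
\phi:R\otimes\cK\to\prod_iA((t_i)).
\]

For $F\in V_{\le p}\otimes\cK$, let $\bar F\in R_p\otimes\cK$ be the class of
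its component of weight $p$. Then $F$ raises the filtration of $M$ by at most
$p$, and induces the operator $\Res\phi(\bar F)\in A$ on $\gr M$. On $M$ we have
the commutator formula
\[
[u\otimes f,v\otimes g]=\sum_{j\ge0}\frac1{j!}\,u_{(j)}v\otimes f^{(j)}g .
\]
So if $F'\in V_{\le p'}\otimes\cK$, then $[F,F']$ is given by an element of
$V_{\le p+p'-1}\otimes\cK$ whose class is $\{\bar F,\bar F'\}$. Here the bracket
on $R\otimes\cK$ is $\cK$-linear.

Choose finitely many homogeneous elements of $V$ whose classes generate $R$.
Their modes generate $A$, because $\phi$ is a homomorphism. Let $u\in V_p$ be
one of them. For $r\gg0$, we have $\Res\phi(u\otimes f)=0$ whenever
$f\in\prod_it_i^r\CC[[t_i]]$. Moreover, the space
\[
\cK\Big/\Big(\Gamma(U,\Omega^{1-p})+\prod_it_i^r\CC[[t_i]]\Big)
=H^1\Big(C,\Omega^{1-p}\big(-r\textstyle\sum_ic_i\big)\Big)
\]
is finite-dimensional. Hence we can choose $F_j\in V_{p_j}\otimes\cK$, for
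$j=1,\dots,N$, with classes $h_j:=\bar F_j$, such that
\begin{equation}\label{e:gen}
\text{the elements }\Res\phi(h_j)\text{ generate the algebra }A/I.
\end{equation}
Here $I$ is the ideal generated by all the elements
$\Res\phi(\bar\sigma_{u,\mu})$, with $\sigma_{u,\mu}$ as in \eqref{e:sigma}.

\subsection{The deformed coinvariants}

Let $M_\hbar:=\bigoplus_p\hbar^pF_pM$ be the Rees module, so that
$M_\hbar/\hbar M_\hbar=\gr M$. It carries the operators
$\Theta_j:=\hbar^{p_j}F_j$ and $\Sigma_{u,\mu}:=\hbar^p\sigma_{u,\mu}$, where
$u\in V_p$. On $M_\hbar[\hbar^{-1}][[\xi]]$, define
\begin{gather*}
g_j:=\exp(\xi_j\Theta_j/\hbar),\qquad g:=g_1\cdots g_N,\qquad
\Sigma^g_{u,\mu}:=g^{-1}\Sigma_{u,\mu}\,g,\\
x_j:=g^{-1}\circ\hbar\frac{\partial}{\partial\xi_j}\circ g
=\hbar\frac{\partial}{\partial\xi_j}
+(g_{j+1}\cdots g_N)^{-1}\Theta_j(g_{j+1}\cdots g_N).
\end{gather*}
By the commutator formula, $\hbar^{-1}[\Theta_j,-]$ preserves the class of
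operators $\hbar^pF$ with $F\in V_{\le p}\otimes\cK$, and acts on $\bar F$ by
$\{h_j,-\}$. Therefore $\Sigma^g_{u,\mu}$ and $x_j$ preserve $M_\hbar[[\xi]]$.
Modulo $\hbar$, they act by the following elements of $A[[\xi]]$, where
$\gamma_j:=\exp(-\xi_j\{h_j,-\})$:
\begin{equation}\label{e:symbols}
\bar\Sigma^g_{u,\mu}=\Res\phi\big(\gamma_N\cdots\gamma_1(u\otimes\mu)\big),
\qquad
\bar x_j=\Res\phi\big(\gamma_N\cdots\gamma_{j+1}h_j\big).
\end{equation}

Let $\nn:=(\hbar,\xi_1,\dots,\xi_N)$, and let $\cH$ be the $\nn$-adic
completion of
\[
M_\hbar[[\xi]]\Big/\sum_{u,\mu}\Sigma^g_{u,\mu}M_\hbar[[\xi]].
\]
By construction, the operators $x_j,\xi_j$ satisfy the relations of $\cW$ and
commute with every $\Sigma^g_{u,\mu}$. They also preserve the $\nn$-adic
filtration. So $\cH$ is a $\cW$-module. On $\cH/\nn\cH=\gr M/I\gr M$, the
operator $x_j$ acts by $\Res\phi(h_j)$. By \eqref{e:gen}, this quotient is
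finitely generated over $\CC[x]$. By completeness, $\cH$ is finitely generated
over $\cW$.

Setting $\xi=0$ defines a map from $\cH$ to the $\hbar$-adic completion of the
Rees module of $\VV$, which is isomorphic to $(\gr\VV)[[\hbar]]$. This map kills
each $\xi_j\cH$ and is surjective modulo $\hbar$. So it only remains to check
the hypothesis of Proposition \ref{p:finite} on the support of $\cH/\hbar\cH$.

Let $\cA$ be the $\xi$-adic completion of the quotient of $A[[\xi]]$ by the
ideal generated by the $\bar\Sigma^g_{u,\mu}$. By \eqref{e:gen} and
completeness, the map
\begin{equation}\label{e:onto}
\CC[x][[\xi]]\to\cA,\qquad x_j\mapsto\bar x_j,
\end{equation}
is surjective. Its kernel acts by zero on $\cH/\hbar\cH$ modulo each power of
$(\xi)$. Since $\cH/\hbar\cH$ is finitely generated over $\CC[x][[\xi]]$, it is
$\xi$-adically separated. Hence the kernel of \eqref{e:onto} annihilates it.

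\subsection{The support is isotropic}

\begin{proposition}\label{p:iso}
Let $\cA\to\CC[[s_1,\dots,s_d]]$ be a homomorphism sending each $\xi_j$ into the
maximal ideal. Denote the images of $\bar x_j,\xi_j$ again by $x_j,\xi_j$. Then
$\sum_jd\xi_j\wedge dx_j=0$.
\end{proposition}

\begin{proof}
Composing $\phi$ with $A\to\cA\to\CC[[s]]$, we regard it as a homomorphism with
values in $\cK[[s]]=\prod_i\CC((t_i))[[s]]$. For a homomorphism
$\chi:R\to\cK[[s]]$, we define $\omega(\chi)$ factor by factor. It lies in
$\cK[[s]]$ by Lemma \ref{l:pull}(i).

Put $\phi^{(j)}:=\phi\gamma_N\cdots\gamma_{j+1}$ and $\psi:=\phi^{(0)}$. Then
$\phi^{(N)}=\phi$ and $\phi^{(j-1)}=\phi^{(j)}\gamma_j$, while
$x_j=\Res\phi^{(j)}(h_j)$ by \eqref{e:symbols}. Applying Lemma
\ref{l:pull}(iii) $N$ times and taking residues, we get
\begin{equation}\label{e:diff}
\Res\omega(\phi)-\Res\omega(\psi)
=\sum_j(\partial_1\xi_j\,\partial_2x_j-\partial_2\xi_j\,\partial_1x_j).
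\end{equation}
We claim that both terms on the left vanish.

Let $\phi_i$ be the $i$-th component of $\phi$. Since $\CC[[s]]$ is reduced,
\eqref{e:chi} gives a homomorphism $\chi_i:R\to\CC[[t_i,s]]$ with
$\chi_i(u)=t_i^p\phi_i(u)$ for $u\in R_p$. By \eqref{e:scale},
$\omega(\phi_i)=t_i^{-1}\omega(\chi_i)$. By Lemma \ref{l:pull}(i) and (ii), the
residue of this series is $\omega(\chi_i|_{t_i=0})$. This is zero, because
$\chi_i|_{t_i=0}$ is a point of the isotropic variety $Z_{M_i}$. Thus
$\Res\omega(\phi)=0$.

Next, the relations $\bar\Sigma^g_{u,\mu}=0$ say that $\Res(\mu\,\psi(u))=0$
for all $u\in R_p$ and $\mu\in\Gamma(U,\Omega^{1-p})$. By Serre duality, the
annihilator of $\Gamma(U,\Omega^{1-p})$ in $\cK$ under the residue pairing is
$\Gamma(U,\Omega^p)$. Expansion at the marked points is injective, since every
component of $C$ contains one of them. Hence $\psi$ is the expansion of a
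homomorphism of graded algebras
\[
\Psi:R\to\bigoplus_p\Gamma(U,\Omega^p)[[s]].
\]

Let $U'\subset U$ be an affine open subset on which $\Omega$ has a generator
$\nu$. Define $\Psi_\nu:R\to\cO(U')[[s]]$ by $\Psi_\nu(u):=\Psi(u)/\nu^p$ for
$u\in R_p$. For each component $U''$ of the normalization of $U'$, the ring
$\cO(U'')[[s]]$ is a regular noetherian domain. So $\omega(\Psi_\nu)$ is defined
on $U''$ and lies in this ring, by Lemma \ref{l:pull}(i). By Lemma
\ref{l:pull}(ii), its values at the two preimages of a node agree. Therefore
$\omega(\Psi_\nu)\in\cO(U')[[s]]$.

By \eqref{e:scale}, the product $\omega(\Psi_\nu)\nu$ is independent of $\nu$.
These products glue to an element of $\Gamma(U,\Omega)[[s]]$, and its expansion
at the marked points is $\omega(\psi)$, again by \eqref{e:scale}. The residue
theorem gives $\Res\omega(\psi)=0$. So \eqref{e:diff} vanishes for every pair
$\partial_1,\partial_2$ of partial derivatives, as required.
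\end{proof}

\subsection{End of the proof}

Let $\pp$ be a prime of $\CC[x][[\xi]]$ containing the kernel of
\eqref{e:onto}. We must show that $d:=2N-\hgt\pp$ is at most $N$, and we may
assume $d>0$. Any maximal ideal containing $\pp$ has the form $(x-a,\xi)$ with
$a\in\CC^N$. Let $A'$ be the quotient of $\CC[[x-a,\xi]]$ by a minimal prime
over $\pp$. This is a complete local domain of dimension $d$, and it receives a
map from $\cA$. It is finite over a subring $\CC[[z_1,\dots,z_d]]$, where the
$z_i$ are linear forms in $x-a$ and $\xi$.

Choose an element of $A'$ which generates its fraction field over that of
$\CC[[z]]$. Let $\delta\in\CC[[z]]$ be the discriminant of its minimal
polynomial. For general $b_2,\dots,b_d\in\CC$, the injective substitution
\[
z_1=s_1^e,\qquad z_i=s_1^e(b_i+s_i)\quad(i\ge2)
\]
turns $\delta$ into a power of $s_1$ times a unit. By the Abhyankar--Jung
theorem \cite{PR}, the minimal polynomial then has a root in $\CC[[s]]$ for
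suitable $e\ge1$. Since $\CC[[s]]$ is integrally closed, the substitution
extends to a local homomorphism $A'\to\CC[[s]]$.

The Jacobian determinant of the substitution is nonzero. So the $d$ vectors
$(\partial x/\partial s_i,\partial\xi/\partial s_i)$ in
$(\Frac\CC[[s]])^{2N}$ are linearly independent. By Proposition \ref{p:iso},
they span an isotropic subspace for the standard symplectic form. Hence
$d\le N$. Proposition \ref{p:finite} now shows that $\gr\VV$, and therefore
$\VV$, is finite-dimensional. \qed

\begin{thebibliography}{GKKP11}

\bibitem[AN03]{AN} T.~Abe and K.~Nagatomo, \emph{Finiteness of conformal blocks
over compact Riemann surfaces}, Osaka J. Math. \textbf{40} (2003).

\bibitem[Ara15]{Ara} T.~Arakawa, \emph{Associated varieties of modules over
Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras}, Int. Math. Res.
Not. (2015).

\bibitem[AK18]{AK} T.~Arakawa and K.~Kawasetsu, \emph{Quasi-lisse vertex
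algebras and modular linear differential equations}, in: Lie groups, geometry,
and representation theory, Progr. Math. \textbf{326}, Birkh\"auser, 2018.

\bibitem[Bea00]{Bea} A.~Beauville, \emph{Symplectic singularities}, Invent.
Math. \textbf{139} (2000).

\bibitem[BR18]{BR} C.~Beem and L.~Rastelli, \emph{Vertex operator algebras,
Higgs branches, and modular differential equations}, J. High Energy Phys.
(2018), no.~8.

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, \emph{Quantization of Hitchin's
integrable system and Hecke eigensheaves}, preprint.

\bibitem[BG03]{BG} K.~A. Brown and I.~Gordon, \emph{Poisson orders, symplectic
reflection algebras and representation theory}, J. Reine Angew. Math.
\textbf{559} (2003).

\bibitem[CG97]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and
complex geometry}, Birkh\"auser, 1997.

\bibitem[DGT24]{DGT} C.~Damiolini, A.~Gibney, and N.~Tarasca, \emph{On
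factorization and vector bundles of conformal blocks from vertex algebras},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).

\bibitem[EH24]{EH} J.~van Ekeren and R.~Heluani, \emph{The first chiral
homology group}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem[ES10a]{ESdm} P.~Etingof and T.~Schedler, \emph{Poisson traces and
$D$-modules on Poisson varieties}, with an appendix by I.~Losev, Geom. Funct.
Anal. \textbf{20} (2010).

\bibitem[ES10b]{ESw} P.~Etingof and T.~Schedler, \emph{Traces on finite
$\cW$-algebras}, Transform. Groups \textbf{15} (2010).

\bibitem[Fle81]{Fle} H.~Flenner, \emph{Rationale quasihomogene
Singularit\"aten}, Arch. Math. \textbf{36} (1981).

\bibitem[FBZ04]{FBZ} E.~Frenkel and D.~Ben-Zvi, \emph{Vertex algebras and
algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[Gin01]{Gin} V.~Ginzburg, \emph{The global nilpotent variety is
Lagrangian}, Duke Math. J. \textbf{109} (2001).

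\bibitem[GKK10]{GKK} D.~Greb, S.~Kebekus, and S.~Kov\'acs, \emph{Extension
theorems for differential forms and Bogomolov--Sommese vanishing on log
canonical varieties}, Compos. Math. \textbf{146} (2010).

\bibitem[GKKP11]{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs, and T.~Peternell,
\emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES
\textbf{114} (2011).

\bibitem[GJS23]{GJS} S.~Gunningham, D.~Jordan, and P.~Safronov, \emph{The
finiteness conjecture for skein modules}, Invent. Math. \textbf{232} (2023).

\bibitem[HTT08]{HTT} R.~Hotta, K.~Takeuchi, and T.~Tanisaki,
\emph{$D$-modules, perverse sheaves, and representation theory}, Progr. Math.
\textbf{236}, Birkh\"auser, 2008.

\bibitem[Hua05]{Hua} Y.-Z. Huang, \emph{Differential equations and intertwining
operators}, Commun. Contemp. Math. \textbf{7} (2005).

\bibitem[Kal06]{Kal} D.~Kaledin, \emph{Symplectic singularities from the
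Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).

\bibitem[KS12]{KS} M.~Kashiwara and P.~Schapira, \emph{Deformation quantization
modules}, Ast\'erisque \textbf{345} (2012).

\bibitem[Kov00]{Kov} S.~Kov\'acs, \emph{A characterization of rational
singularities}, Duke Math. J. \textbf{102} (2000).

\bibitem[Lau88]{Lau} G.~Laumon, \emph{Un analogue global du c\^one nilpotent},
Duke Math. J. \textbf{57} (1988).

\bibitem[Li04]{Li} H.~Li, \emph{Vertex algebras and vertex Poisson algebras},
Commun. Contemp. Math. \textbf{6} (2004).

\bibitem[Los17]{Los} I.~Losev, \emph{Bernstein inequality and holonomic
modules}, Adv. Math. \textbf{308} (2017).

\bibitem[PR12]{PR} A.~Parusi\'nski and G.~Rond, \emph{The Abhyankar--Jung
theorem}, J. Algebra \textbf{365} (2012).

\bibitem[Sei66]{Sei} A.~Seidenberg, \emph{Derivations and integral closure},
Pacific J. Math. \textbf{16} (1966).

\bibitem[Zhu96]{Zhu} Y.~Zhu, \emph{Modular invariance of characters of vertex
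operator algebras}, J. Amer. Math. Soc. \textbf{9} (1996).

\end{thebibliography}
\end{document}
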